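# Isolated singularities for Lane–Emden equations of real order: rigidity up to dimension 22, and failure of the Gidas–Spruck theorem in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study isolated singularities of $(-\Delta)^\sigma u=u^q$ for real $\sigma\in(0,n/2)$. For all orders when $n\le22$, and in all dimensions when $\sigma\le3$, we classify the singular solutions of the critical equation and determine the local asymptotics at critical and subcritical exponents. In this range this answers a question of Jin and Xiong. We then show that the picture does not extend to all orders. In high dimension and high order the Gidas–Spruck theorem fails, including for polyharmonic equations: there are at least $c\sqrt n$ different oscillating singularities.

## 1. Introduction

Let $n\ge1$ and $0<\sigma<n/2$. Put
$$\alpha=\frac n2-\sigma,\qquad \beta=\frac n2+\sigma,\qquad q_*=\frac n{n-2\sigma},\qquad p=\frac{n+2\sigma}{n-2\sigma}.$$
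Let $If=c_{n,\sigma}|x|^{-2\alpha}*f$ be the inverse of $(-\Delta)^\sigma$. As in [CLO, JX], we use the integral form of the equation. For $q>q_*$, the global and local problems are
$$u=I(u^q)\quad\text{in }\mathbb R^n\setminus\{0\},\tag{1}$$
$$u=I(u^q1_{B_1})+u_0\quad\text{in }B_1\setminus\{0\},\tag{2}$$
where $u_0$ is positive and smooth in $B_1$. Solutions are positive and continuous away from $0$. They are *singular* if they are unbounded near $0$. With $\gamma=2\sigma/(q-1)$, equation (1) has a solution $v_c|x|^{-\gamma}$ for a unique constant $v_c>0$.

For $\sigma=1$ there are two classical theorems.

* **Gidas–Spruck [GS].** If $q_*<q<p$, singular solutions satisfy $|x|^\gamma u\to v_c$ as $x\to0$.
* **Caffarelli–Gidas–Spruck [CGS].** If $q=p$, the global singular solutions form, up to dilation, a one-parameter family with $|x|^\alpha u$ periodic in $\log|x|$. Every local singular solution is asymptotic to one of these Delaunay solutions. The relative error is $O(|x|)$ [KMPS].

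Andrade and do Ó [AO1] pursued this picture for fourth order systems and proposed extending it to general order.

### Previous results

For $q=p$, Chen, Li and Ou [CLO] proved radial symmetry of singular solutions of (1). Jin and Xiong [JX] proved local bounds and constructed periodic solutions for all real orders, leaving the classification as an open question. The classification is now known in these cases:

* $\sigma=2$, by Frank and König [FK], and all integers $\sigma$, by König [K].
* $0<\sigma<1$ with $n\ge2$, by Jin, Liao and Xiong ([JLX] and the sequel announced there). See also [B] for $\sigma=1/2$ and [A+] for $\sigma<1$ close to $1$.

I know of no classification for any non-integer $\sigma>1$. Local asymptotics are in [JLX] and its sequel for $\sigma<1$, and in [AO2, R] for $\sigma=2$.

The Gidas–Spruck theorem has been extended to $\sigma<1$ [YZ], to $\sigma=2$ [Y] and to $\sigma=3$ [AW]. See [HLY] for partial results at general integer order. I know of no earlier counterexample at any order.

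### New results

Our rigidity theorems assume
$$n\le22,\qquad\text{or}\qquad\sigma\le3,\qquad\text{or}\qquad n-2\sigma\le4.\tag{A}$$
The kernel $K$ and the conserved energy $H$ are defined in §2 and §5.

**Theorem 1 (classification).** Assume (A) and $q=p$. Let $H_c=\frac\sigma n v_c^{p+1}$. There are positive, even, periodic functions $v_h$, $0<h\le H_c$, with $H(v_h)=h$, such that the singular solutions of (1) are exactly
$$u(x)=|x|^{-\alpha}v_h(\tau-\log|x|),\qquad 0<h\le H_c,\quad\tau\in\mathbb R.$$
We have $v_{H_c}\equiv v_c$. For $h<H_c$, $v_h$ has a least period $T_h$ and is strictly decreasing on $[0,T_h/2]$. The solutions of $\phi=K*(pv_h^{p-1}\phi)$ of subexponential growth form a two-dimensional space.

**Theorem 2 (local asymptotics).** Assume (A), and let $u$ be a singular solution of (2).

(a) Let $q=p$ and $n\ge2$. Suppose $u_0$ is admissible, as defined in §6. Then a unique singular solution $u_\infty$ of (1) satisfies $u=u_\infty(1+O(|x|))$ as $x\to0$.

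(b) If $q_*<q<p$, then $|x|^\gamma u(x)\to v_c$ as $x\to0$.

**Theorem 3 (failure in high dimensions).** For every $\varepsilon>0$ there are $n_0$ and $c>0$ with the following property. If
$$n\ge n_0,\qquad \varepsilon\le\frac\sigma n\le\frac12-\varepsilon,\qquad q_*+\varepsilon\le q\le\frac1\varepsilon,\qquad|q-p|\ge\varepsilon,$$
then (1) has at least $c\sqrt n$ solutions $|x|^{-\gamma}v(-\log|x|)$ with $v$ smooth, positive, periodic and nonconstant. Their least periods are pairwise distinct.

For example, $(-\Delta)^mu=u^2$ in $\mathbb R^{5m}\setminus\{0\}$ lies in the Gidas–Spruck range. For every large integer $m$ it has radial solutions for which $|x|^{2m}u$ has no limit at $0$. They satisfy $(-\Delta)^ju>0$ for $0\le j\le m$, by (1). Multiplying by a constant unit vector with nonnegative entries gives counterexamples for the higher order versions of the systems in [AO1].

I do not claim that (A) is sharp, and I do not compute $n_0$. After Theorem 1 and [K], the critical classification remains open only for non-integer $\sigma>3$ with $n\ge23$ and $n-2\sigma>4$.

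### Method and credit

The new tool for rigidity is a bound on the argument of the Mellin symbol (§3). It gives a two-dimensionality theorem (§4) without an extension problem or an ODE. The multipliers were suggested by the monotonicity formula of Frank, Lenzmann and Silvestre [FLS], and by the Popov and Zames–Falb criteria of control theory [ZF]. The passage from two-dimensionality to classification in §5 follows the Hamiltonian scheme of [JLX].

Theorem 3 rests on a central limit theorem. At high order the equation behaves like one with a long delay, and periodic solutions reappear as they do for delay equations.

## 2. Reduction to the line

Put $t=-\log|x|$ and $S_\tau f=f(\cdot+\tau)$. In polar coordinates,
$$I\big(|x|^{-\beta}F(t)\big)=|x|^{-\alpha}(K*F)(t),\qquad K(t)=c_{n,\sigma}\int_{S^{n-1}}(2\cosh t-2\theta_1)^{-\alpha}d\theta .$$
The kernel $K$ is positive, even, integrable, and decreasing on $(0,\infty)$. The classical formula for Riesz potentials of powers gives, for $|\operatorname{Re}z|<\alpha$,
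$$\int K(t)e^{-zt}dt=\frac1{P(z)},\qquad P(z)=4^\sigma\frac{\Gamma(\frac{\beta+z}2)\Gamma(\frac{\beta-z}2)}{\Gamma(\frac{\alpha+z}2)\Gamma(\frac{\alpha-z}2)}.$$
For $t>0$, $e^{\alpha t}K(t)$ is an even analytic function of $e^{-t}$. Hence
$$K=c_0e^{-\alpha|t|}+R,\qquad |R|+|R'|\le Ce^{-(\alpha+2)|t|}\ \ (|t|\ge1),\qquad\int_0^1t|R'|\,dt<\infty.\tag{3}$$
We also use the product formula and Stirling's formula:
$$\Big|\frac{\Gamma(x+i\tau)}{\Gamma(x)}\Big|^2=\prod_{k\ge0}\Big(1+\frac{\tau^2}{(x+k)^2}\Big)^{-1}\quad(x>0),\tag{4}$$
$$P(\nu+i\xi)=(\xi-i\nu)^{2\sigma}\big(1+O(\xi^{-2})\big)\quad(\xi\to+\infty).\tag{5}$$
Formula (5) is locally uniform in $\nu$.

Put $\mu=\gamma-\alpha\in(-\alpha,\alpha)$ and $K_\mu=e^{-\mu t}K$. Then $u=|x|^{-\gamma}v(t)$ solves (1) if and only if
$$v=K_\mu*v^q.\tag{6}$$
Thus $v_c^{q-1}=P(\mu)$. The critical case is $\mu=0$, and the subcritical case is $\mu>0$.

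**Lemma 4.** If $q_*<q\le p$, every singular solution of (1) has the form $|x|^{-\gamma}v(t)$ with $|v'|\le\gamma v$.

*Proof.* We use moving spheres, as in [L]. Let $B=B_\lambda(x_0)$ with $\lambda<|x_0|$. Let $x^*$ be the inversion of $x$ in $\partial B$, and put $u_B(x)=(\lambda/|x-x_0|)^{2\alpha}u(x^*)$. For $x\in B$,
$$u(x)-u_B(x)=\int_Bk_B(x,y)\Big[u^q-\Big(\frac\lambda{|y-x_0|}\Big)^{2\alpha(p-q)}u_B^q\Big]dy,$$
where $0<k_B\le c_{n,\sigma}|x-y|^{-2\alpha}$. Since $u$ is bounded on $B$,
$$\sup_B(u-u_B)_+\le C\,|B\cap\{u>u_B\}|^{2\sigma/n}\sup_B(u-u_B)_+ .$$
So $u\le u_B$ in $B$ whenever this measure is small, and in particular for small $\lambda$.

If $u\le u_B$ in $B$, the integral identity makes the inequality strict, because $u_B$ is unbounded near $0^*$. The measure is then small for nearby $\lambda$. Hence $u\le u_B$ in $B$ for all $\lambda<|x_0|$.

Letting $B$ tend to half-spaces shows that $u$ is radial and nonincreasing. Letting $\lambda\uparrow|x_0|$ gives $r^{2\alpha}u(r)\le s^{2\alpha}u(s)$ whenever $r<s$ and $1/r+1/s=1/|x_0|$. Thus $-\gamma\le v'/v\le2\alpha-\gamma\le\gamma$. ∎

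For $q_*<q\le p$, let $\mathcal M$ be the set of nonnegative, locally Lipschitz solutions of (6) with $|v'|\le\gamma v$. They satisfy
$$v(t)\ge v(t)^q\int K_\mu(s)e^{-q\gamma|s|}ds.$$
So $\mathcal M$ is uniformly bounded, and compact for locally uniform convergence. Its nonzero elements are positive and $C^1$. By Lemma 4, it contains all positive periodic solutions of (6). These are smooth, by (5) and bootstrapping.

**Lemma 5.** A solution of (1) or (2) with $u=o(|x|^{-\gamma})$ at $0$ is bounded near $0$.

*Proof.* For $0<a<2\alpha$ we have $I(|y|^{-2\sigma-a})=C_a|x|^{-a}$. Fix $0<a<2\sigma/q$, and $\eta>0$ with $\eta\max(C_a,C_\gamma)\le\frac12$. In a small ball $B$ about $0$,
$$u\le\eta\, I(|y|^{-2\sigma}u1_B)+C.$$
Iteration gives $u\le2^{-k}C|x|^{-\gamma}+2C|x|^{-a}$ for every $k$. So $u^q\le C|x|^{-aq}$, whose potential is bounded near $0$. ∎

## 3. The argument of the symbol

This is the only place where (A) is used.

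**Lemma 6.** Assume (A).

(a) There are $\nu\in(\alpha,\min(\alpha+2,\beta))$, $b>\sigma$ and $c>0$ such that
$$\Phi(\xi):=-\operatorname{Re}\big[(b-i\xi)P(\nu+i\xi)\big]\ge c\qquad(\xi\in\mathbb R).$$
If $n\ge2$, one can take $\nu>1$.

(b) If $0<\mu<\alpha$, there are $0<a_1\le a_2$ such that
$$\operatorname{Re}\Big[-i\xi\,\frac{a_2-i\xi}{a_1-i\xi}\,P(\mu+i\xi)\Big]<0\qquad(\xi\ne0).$$

*Proof.* Let $\xi=2\tau>0$, and put
$$\rho(x)=\operatorname{Im}\frac{\Gamma'}{\Gamma}(x+i\tau)=\sum_{k\ge0}\frac\tau{(x+k)^2+\tau^2},\qquad A(x,y)=\int_x^y\rho,\qquad g(x)=A(0,x).$$
The function $g$ is increasing, and strictly concave on $[0,\infty)$. Also $A(x,x+1)=\arg(x+i\tau)$, and modulo $2\pi$,
$$-\arg P(\nu+i\xi)=A\big(\tfrac{\alpha-\nu}2,\tfrac{\beta-\nu}2\big)-A\big(\tfrac{\alpha+\nu}2,\tfrac{\beta+\nu}2\big).\tag{7}$$
Write $\theta_x=\arctan(\tau/x)$. Maximizing in $\tau$ gives
$$\theta_x-\theta_y\le\arcsin\frac{y-x}{y+x}\qquad(0<x<y).\tag{8}$$

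(a) For $\nu$ in the stated interval, $P(\nu)<0$, so $\Phi(0)>0$. Let $\Xi$ be the right side of (7) plus $A(\frac b2,\frac b2+1)$. Then $\Phi(\xi)>0$ if $\frac\pi2<\Xi<\frac{3\pi}2$. By (5),
$$\Phi(\xi)=(2\sigma\nu-b)\xi^{2\sigma}+O(\xi^{2\sigma-1}).\tag{9}$$

*Case $\sigma\ge1$.* Take $\nu=\alpha+1$ and $b=n-1$. Then $2\sigma\nu-b=2\alpha(\sigma-1)+1>0$, and
$$\Xi=A(-\tfrac12,\sigma-\tfrac12)-A(\alpha+\tfrac12,\alpha+\sigma-\tfrac12)\ge A(-\tfrac12,\tfrac12)>\tfrac\pi2 .$$
Since $A(-\frac12,\frac32)=\pi$,
$$\Xi-\pi=g(\sigma-\tfrac12)+g(\alpha+\tfrac12)-g(\tfrac32)-g(\alpha+\sigma-\tfrac12).$$
If $\sigma\le3$ or $\alpha\le2$, this is at most $A(\frac32,\frac52)<\frac\pi2$.

Suppose $n\le22$. The expression is nondecreasing in $\alpha$, so we may take $\alpha+\sigma=11$. Concavity then bounds it by
$$A(\tfrac32,\tfrac{11}2)-A(\tfrac{11}2,\tfrac{21}2)=\sum_{x=3/2,\,5/2,\,7/2}(\theta_x-\theta_{x+4})+(\theta_{9/2}-\theta_{17/2}-\theta_{19/2}).$$
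The last bracket is negative, because $\arctan$ is subadditive and $\frac2{17}+\frac2{19}>\frac29$. By (8), the sum is at most
$$\arcsin\tfrac47+\arcsin\tfrac49+\arcsin\tfrac4{11}<0.61+0.47+0.38<\tfrac\pi2.$$
Together with (9), this proves the claim.

*Case $\sigma<1$.* First take $\nu=n/2$ and $b=\sigma$. Then
$$\Xi=A(-\tfrac\sigma2,1+\tfrac\sigma2)-A(\tfrac{n-\sigma}2,\tfrac{n+\sigma}2).$$
The function
$$Q(x)=\rho(x)+\rho(1-x)=\frac{\pi\sinh2\pi\tau}{\cosh2\pi\tau-\cos2\pi x}$$
is even, $1$-periodic and decreasing on $(0,\frac12)$, with $\int_0^1Q=\pi$. The first term of $\Xi$ equals $\frac\pi2+\frac12\int_{-\sigma/2}^{\sigma/2}Q<\pi$. The subtracted term is positive and at most its value for $n=1$, which is
$$\frac12\int_{(1-\sigma)/2}^{(1+\sigma)/2}Q<\frac12\int_{-\sigma/2}^{\sigma/2}Q .$$
So $\Phi>0$ everywhere.

Now take $\nu=n/2+\eta$ and $b=\sigma(1+\eta)$. By (5) and Cauchy's estimates, $\partial_\eta\Phi=\sigma\xi^{2\sigma}+O(\xi^{2\sigma-1})$, uniformly for small $\eta$. For small $\eta>0$, this gives a positive lower bound outside a fixed compact set of $\xi$. Continuity gives one inside it.

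(b) Put $d=\frac{\alpha-\mu}2$ and $D=\frac{\alpha+\mu}2$. If $\sigma\le1$, the right side of (7), with $\nu=\mu$, lies in $(0,\frac\pi2)$, and we take $a_1=a_2$.

If $\sigma>1$, take $a_1=2d$ and $a_2=2D$. The expression in brackets then has argument $-\frac\pi2-\Theta$, where
$$0<\Theta=A(d+1,d+\sigma)-A(D+1,D+\sigma)\le g(\sigma)+g(\alpha+1)-g(1)-g(\alpha+\sigma).$$
We need $\Theta<\pi$. If $\sigma\le3$ or $\alpha\le2$, then $\Theta\le A(1,3)<\pi$. If $n\le22$, the argument used in (a) gives
$$\Theta\le A(1,6)-A(6,11)\le\sum_{j=1}^5\arcsin\frac5{2j+5}<2.7 .\qquad∎$$

## 4. A two-dimensionality theorem

In §§4–6 we take $q=p$ and fix $\nu,b$ from Lemma 6(a). Call a Lipschitz function $V$ *tame* if
$$0\le V\le V_*,\qquad|V'|\le2bV.$$
Here $V_*$ is any fixed bound, on which constants may depend. Put
$$X_\pm=e^{\pm\nu t}L^2(\mathbb R),\qquad X=e^{\nu|t|}L^2(\mathbb R)=X_++X_-,\qquad N=\operatorname{span}\{e^{\alpha t},e^{-\alpha t}\}.$$
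On $\mathcal M$, convergence in $X$ is the same as locally uniform convergence.

Since $\nu>\alpha$, convolution with $K$ is not defined on $X$. We extend it modulo $N$. Let $\kappa=2\alpha c_0$. For $f\in X$, let $\mathcal Kf$ be the set of functions
$$w=y+R*f\qquad\text{with}\qquad\alpha^2y-y''=\kappa f.\tag{10}$$
This is a coset of $N$. It contains $K*f$ if $f=O(e^{a|t|})$ with $a<\alpha$.

Put $K_\pm=K-c_0e^{\pm\alpha t}$. By (3), $e^{\mp\nu t}K_\pm\in L^1$, and $K_\pm*f\in\mathcal Kf$ for $f\in X_\pm$. Hence $\mathcal K:X\to X/N$ is bounded. By analytic continuation, the Fourier transform of $e^{-\nu t}K_+$ is $1/P(\nu+i\xi)$. Define
$$\mathcal L_V\phi=\phi-\mathcal K(V\phi)\in X/N,\qquad E_V=\ker\mathcal L_V .$$

**Proposition 7.** The following hold uniformly for tame $V$.

(i) The map $\phi\mapsto\phi-K_\pm*(V\phi)$ has a bounded inverse on $X_\pm$.

(ii) $\dim E_V=2$, and $\operatorname{dist}_X(\phi,E_V)\le C\|\mathcal L_V\phi\|$.

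(iii) Let $V_k\to V$ pointwise, with $V_k$ tame. If $\phi_k$ is bounded in $X$ and $\mathcal L_{V_k}\phi_k\to0$, then a subsequence converges in $X$ to an element of $E_V$.

*Proof.* (i) By reflection it suffices to treat $X_+$. Conjugating by $e^{\nu t}$, we must invert $1-T$ on $L^2$. Here $T=\mathcal AV$, and $\mathcal A$ is the Fourier multiplier $1/P(\nu+i\xi)$.

For $\phi\in H^1$, put $\psi=T\phi$, $f=\phi-\psi$ and $Z=\partial_t+b$. Since $\widehat{V\phi}=P(\nu+i\xi)\hat\psi$, Lemma 6(a) gives
$$\langle V\phi,Z\psi\rangle\le-c\|\psi\|_2^2 .$$
On the other hand, tameness gives
$$\langle V\phi,Z\psi\rangle=\int\big(bV-\tfrac12V'\big)\psi^2+\langle Z^*(Vf),\psi\rangle\ge-C\|f\|_{H^1}\|\psi\|_2 .$$
Therefore $\|\phi\|_2\le C\|(1-T)\phi\|_{H^1}$.

By (5), $T$ maps $H^s$ to $H^{\min(s+2\sigma,1)}$ for $0\le s\le1$. So some power $T^j$ maps $L^2$ boundedly to $H^1$. For $\phi\in L^2$, apply the last estimate to $T^j\phi$, and use $1-T^j=\sum_{i<j}T^i(1-T)$. This gives
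$$\|\phi\|_2\le C\|(1-T)\phi\|_2 .$$
The same bound holds for $sV$, $0\le s\le1$. The method of continuity gives invertibility.

(ii) Split a right-hand side into its restrictions to $t>0$ and $t<0$, and apply (i) to each. This gives a uniformly bounded right inverse of $\mathcal L_V$, and hence the distance estimate. The operators $\mathcal L_{sV}$ are surjective and norm-continuous in $s$, so the dimension of their kernels is constant. At $s=0$ the kernel is $N$.

(iii) Let $e_1,e_2$ be a basis of $E_V$. By dominated convergence, $\mathcal L_{V_k}e_i\to0$. By (ii), $E_{V_k}$ therefore has a basis converging to $e_1,e_2$. Also by (ii), $\operatorname{dist}(\phi_k,E_{V_k})\to0$. The claim follows. ∎

Put $\alpha'=2b/(p-1)$, so that $\alpha'>\alpha$. If $v_1,v_2\ge0$ are bounded and $|v_i'|\le\alpha'v_i$, then
$$v_1^p-v_2^p=W(v_1-v_2),\qquad W=p\int_0^1\big(sv_1+(1-s)v_2\big)^{p-1}ds,\tag{11}$$
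and $W$ is tame.

For $v\in\mathcal M$, write $V=pv^{p-1}$ and $E(v)=E_V$. Let $\Pi_v$ be the orthogonal projection of $X$ onto $E(v)$. Proposition 7(iii) and (11) give:

**Corollary 8.** Let $v_k\ne\tilde v_k$ both converge to $v$ in $\mathcal M$. Then a subsequence of $(\tilde v_k-v_k)/\|\tilde v_k-v_k\|_X$ converges in $X$ to a unit vector of $E(v)$. In particular, $\Pi_v$ is injective on a neighbourhood of $v$ in $\mathcal M$.

## 5. Proof of Theorem 1

### The energy

Consider pairs $(F_i,w_i)$ with $w_i=y_i+R*F_i\in\mathcal KF_i$ as in (10). The first pair will always be bounded and Lipschitz. Define
$$B_t=\frac{\alpha^2y_1y_2-y_1'y_2'}\kappa(t)-\iint_{x<t<s}R'(s-x)\big[F_1(x)F_2(s)+F_2(x)F_1(s)\big]dx\,ds .$$
By (3) and (10),
$$\int_0^1|B_t|\,dt\le C\big(\|F_2\|_X+\|w_2\|_X\big).\tag{12}$$
If the second pair is smooth, differentiation and an integration by parts give $\partial_tB_t=F_1w_2'+F_2w_1'$. Mollifying the second pair, we obtain in general, as distributions,
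$$\partial_t(B_t-F_1w_2)=F_2w_1'-F_1'w_2.\tag{13}$$

For $v\in\mathcal M$, take both pairs equal to $(v^p,v)$. Then
$$H(v):=\frac12B_t-\frac{v(t)^{p+1}}{p+1}=\iint_{x<t<s}|K'(s-x)|\,v(x)^pv(s)^p\,dx\,ds-\frac{v(t)^{p+1}}{p+1}$$
is independent of $t$. It is continuous on $\mathcal M$, and invariant under translation and reflection. Also $H(0)=0$ and $H(v_c)=H_c$.

For $\phi\in E(v)$, use the pairs $(v^p,v)$ and $(V\phi,\phi)$ to define
$$\Lambda(\phi)=\int_0^1(B_t-v^p\phi)\,dt.$$
Suppose $v_k,\tilde v_k\to v$ in $\mathcal M$ and $(\tilde v_k-v_k)/\epsilon_k\to\phi$ in $X$. Bilinearity, (12) and dominated convergence give
$$\big(H(\tilde v_k)-H(v_k)\big)/\epsilon_k\to\Lambda(\phi).\tag{14}$$

**Lemma 9.** Let $v\in\mathcal M$ be nonconstant. Then $\ker\Lambda=\mathbb Rv'$. Moreover, if $v_k,\tilde v_k\to v$ and $H(v_k)=H(\tilde v_k)$, then $\tilde v_k=S_{\tau_k}v_k$ for large $k$, with $\tau_k\to0$.

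*Proof.* We have $v'\in E(v)$, and $\Lambda(v')=0$ by (14) and translation invariance. Since $\dim E(v)=2$, the first claim follows once we show $\Lambda\ne0$.

Choose $f\in C_c^\infty$ with $\int Vv'f\ne0$. Solve $\phi_\pm-K_\pm*(V\phi_\pm)=f$ in $X_\pm$. Let $\lambda_\pm(t)$ be $B_t-F_1w_2$ for the pairs $(v^p,v)$ and $(V\phi_\pm,\phi_\pm-f)$. By (13), $\lambda_\pm'=Vv'f$.

Apply (12) to translates. It shows that the averages of $\lambda_\pm$ over unit intervals tend to $0$ at $\mp\infty$. So the element $\phi_+-\phi_-$ of $E(v)$ satisfies
$$\Lambda(\phi_+-\phi_-)=\int Vv'f\ne0 .$$

For the second claim, the intermediate value theorem gives $\tau_k\to0$ with $S_{\tau_k}v_k-\tilde v_k\perp v'$ in $X$. Suppose this difference is nonzero along a subsequence. Then Corollary 8 and (14) give a unit vector in $\ker\Lambda$ orthogonal to $v'$, which is impossible. ∎

### Solutions near a periodic solution

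Let $\mathcal P\subset\mathcal M$ be the set of positive periodic solutions, including $v_c$.

**Lemma 10.** Through each nonconstant $v\in\mathcal P$ passes a $C^1$ surface in $X$ consisting of periodic solutions, with continuously varying periods and tangent plane $E(v)$. Elements of $E(v)$ grow at most linearly. Near $v$, the values of $H$ on this surface fill a neighbourhood of $H(v)$.

*Proof.* Let $T$ be a period of $v$, and put $K^L(t)=LK(Lt)$. Near $(v,1,0)$ in $H^1(\mathbb R/T\mathbb Z)\times\mathbb R^2$, define
$$\mathcal F(w,L,a)=w-K^L*w^p-av'.$$
This is a $C^1$ Fredholm map of index $2$. At a zero, pairing with $(w^p)'$ gives $a=0$. So $w(\cdot/L)$ solves (6).

Let $(\psi,l,a)$ lie in the kernel of $D\mathcal F(v,1,0)$, so that
$$\psi-K*(V\psi)-l\,(tK)'*v^p-av'=0.$$
Pairing with $Vv'$ gives $a=0$. Since $tv'-K*(Vtv')=(tK)'*v^p$, the function $\psi-l\,tv'$ lies in $E(v)$.

This defines an injective map from the kernel into $E(v)$. The kernel has dimension at least $2$, so the map is bijective and $D\mathcal F$ is onto. The implicit function theorem gives the surface. The last claim follows from (14) and $\Lambda\neq0$. ∎

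**Lemma 11.** A neighbourhood of $v_c$ in $\mathcal M$ consists of periodic solutions. They are translates of the members of a continuous curve $v^s$, $0\le s<s_0$, with $v^0=v_c$, along which $H$ is strictly monotone.

*Proof.* By (4),
$$\frac{P(0)}{P(i\xi)}=\prod_{k\ge0}\frac{1+\xi^2/(\beta+2k)^2}{1+\xi^2/(\alpha+2k)^2}.\tag{15}$$
So $P(i\xi)$ has positive derivative for $\xi>0$, and $P(i\xi_0)=pP(0)$ for a unique $\xi_0>0$. By Proposition 7(ii), $E(v_c)$ is spanned by $\cos\xi_0t$ and $\sin\xi_0t$.

Apply the Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue to $w=K^L*w^p$, among even $2\pi/\xi_0$-periodic functions. It gives solutions $(w_s,L_s)$ with $w_s=v_c+s\cos\xi_0t+o(s)$ and $L_s\to1$. We normalize the first cosine coefficient of $w_s$ to be exactly $s$. In $X$, uniformly in $\tau$,
$$w_s(t/L_s+\tau)=v_c+s\cos\xi_0(t+\tau)+o(s).$$
By a winding number argument, the projections of these solutions cover a neighbourhood of $\Pi_{v_c}v_c$. By Corollary 8, there are no other solutions near $v_c$.

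Put $v^s=w_s(\cdot/L_s)$. Different $s>0$ give different translation orbits, since $s$ is the amplitude of the first harmonic. By Lemma 9, $s\mapsto H(v^s)$ is locally injective on $(0,s_0)$. Being continuous, it is strictly monotone. ∎

These two proofs also show the following, for every $v\in\mathcal P$:
$$\Pi_v\text{ maps each neighbourhood of $v$ in $\mathcal P$ onto a neighbourhood of }\Pi_vv\text{ in }E(v).\tag{16}$$

### The global argument

*Nonperiodic solutions.* Let $v\in\mathcal M$, and suppose $S_{t_k}v\to w$ with $t_k\to+\infty$. If $w$ is nonconstant, Lemma 9 gives $S_{t_k+\tau_k}v=w$ for all large $k$, so $v$ is periodic. If $w=v_c$, then $v$ is periodic by Lemma 11.

Hence every $v\in\mathcal M\setminus\mathcal P$ tends to $0$ at $+\infty$ and has $H(v)=0$. By Lemmas 4 and 5, the singular solutions of (1) correspond exactly to $\mathcal P$.

*Counting orbits.* For $h\notin\{0,H_c\}$, the level set $\{H=h\}$ is compact and consists of nonconstant periodic orbits. Each orbit is open in the level set by Lemma 9. So their number $\#(h)$ is finite.

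For $h'$ near $h$, compactness puts every solution of energy $h'$ near one of these orbits. By Lemmas 9 and 10, exactly one orbit of energy $h'$ lies near each of them. So $\#$ is locally constant.

Since $H$ is bounded on $\mathcal M$, $\#$ vanishes outside $[0,H_c]$. By Lemma 10, nonconstant periodic solutions must then have $0<H<H_c$. Thus the level $H_c$ contains only $v_c$. Compactness and Lemma 11 give $\#(h)=1$ for $h$ slightly below $H_c$, and therefore on all of $(0,H_c)$.

*Shape.* Reflection preserves $H$, so each periodic solution is even about some point.

Each factor in (15) is completely monotone in $\xi^2$. By Bernstein's theorem, $K$ is a mixture of centred Gaussians. Its $T$-periodization is therefore strictly decreasing on $(0,T/2)$.

For an even $T$-periodic solution $v$, consider $f\mapsto K*(Vf)$ on odd $T$-periodic functions. This operator is compact and self-adjoint in $L^2(V\,dt)$, with positive kernel on $(0,T/2)^2$. If $v$ is nonconstant, $v'$ is an eigenfunction with eigenvalue $1$. By the Perron–Frobenius theorem, $v'$ has one sign on $(0,T/2)$ if and only if the second eigenvalue is below $1$. In that case the sign is strict.

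This spectral condition holds at $v_c$ with $T=2\pi/\xi_0$, and it persists under continuation. Here Lemma 9 ensures that solutions near an even solution are even about a nearby point. So the set of $h$ for which $v_h$ is monotone on a half-period is nonempty and open in $(0,H_c)$. It is also closed, by compactness, since Lemma 10 bounds the least periods locally. It is thus the whole interval.

Finally, the linearized solutions of subexponential growth are exactly the elements of $E(v_h)$, by Lemmas 10 and 11. This proves Theorem 1. ∎

## 6. Proof of Theorem 2(a)

Call $u_0$ *admissible* if $(-\Delta)^\sigma u_0=0$ in $B_1$. For non-integer $\sigma$, with $m=\lfloor\sigma\rfloor$, we also require that $u_0$ is positive on $\mathbb R^n$, lies in $W^{2m,1}_{\rm loc}$, and satisfies
$$\int\frac{|\nabla^ku_0|}{1+|y|^{n+2\sigma-k}}\,dy<\infty\qquad(0\le k\le2m).$$
For integer $\sigma$, positive solutions of the differential equation with $(-\Delta)^ju\ge0$ for $j<\sigma$ have this form after rescaling [JX, §2].

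Let $U(t,\theta)=|x|^\alpha u$, and let $w(t)$ be its spherical mean. For singular solutions with admissible $u_0$, Jin and Xiong [JX, Theorem 1.3] proved that, as $t\to\infty$,
$$c\le U\le C,\qquad U=w\,(1+O(e^{-t})).\tag{17}$$
We use admissibility only through (17).

Shrinking the ball and rescaling, we may assume $u$ and $u_0$ are smooth up to $\partial B_1$. By interior estimates for Riesz potentials, all derivatives of $U$ are bounded. Limits of $S_\tau w$ as $\tau\to\infty$ solve (6) and are bounded below. They therefore lie in $\mathcal P=\{H>0\}$. In particular, $|w'|\le\alpha'w$ for $t\ge t_1$, with $t_1$ large. Redefine $w$ to equal $w(t_1)$ for $t<t_1$.

*Step 1: the error in the equation.* By (17), the spherical mean of $U^p$ is $w^p+O(e^{-2t})$. Averaging (2) therefore gives
$$w=K*(w^p+e_1)+e_2+u_0(0)e^{-\alpha t}1_{t>0},\qquad|e_i|\le C\min(1,e^{-2t}).$$
Modulo $N$, the last term equals $-u_0(0)e^{-\alpha t}1_{t<0}$, which lies in $X_-$. Fix $1<\delta<\min(2,\nu)$. Then for $\tau\ge0$,
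$$\big\|S_\tau w-\mathcal K\big((S_\tau w)^p\big)\big\|_{X/N}\le Ce^{-\delta\tau}.\tag{18}$$

*Step 2: $\operatorname{dist}_X(S_\tau w,\mathcal P)\le Ce^{-\delta\tau}$.* Suppose not. Then there are $z_k=S_{\tau_k}w\to v\in\mathcal P$ with $e^{\delta\tau_k}\operatorname{dist}(z_k,\mathcal P)\to\infty$. By (16), choose $v_k\to v$ in $\mathcal P$ with $\Pi_vv_k=\Pi_vz_k$.

By (11) and (18), Proposition 7(iii) applies to $(z_k-v_k)/\|z_k-v_k\|_X$. Its limit is a unit vector of $E(v)$ orthogonal to $E(v)$, a contradiction.

*Step 3: separation of orbits.* Fix $\epsilon>0$ such that all limits of $S_\tau w$ have $H>\epsilon$. Let $\mathcal C=\{H\ge\epsilon\}$, a compact invariant subset of $\mathcal P$. We claim that
$$\|S_{-\tau}(v_1-v_2)\|_X\le Ce^\tau\|v_1-v_2\|_X\qquad(v_i\in\mathcal C,\ \tau\ge0).\tag{19}$$
For $v\in\mathcal C$, elements of $E(v)$ grow at most linearly. So $S_{-L}$ has norm at most $\frac12e^L$ on $E(v)$ for some $L\ge1$. By Corollary 8, (19) holds with $C=1$ and $\tau=L$ for $v_1,v_2$ near $v$.

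Cover $\mathcal C$ by finitely many such neighbourhoods. Iterate the local estimate while the distance between the two translates stays below a Lebesgue number of the cover. Once it exceeds that number, (19) holds at all later times because $\mathcal C$ is bounded.

*Step 4: convergence.* For large integers $j$, choose $v_j\in\mathcal C$ with $\|S_jw-v_j\|_X\le Ce^{-\delta j}$. Then $\|S_{-1}v_{j+1}-v_j\|_X\le Ce^{-\delta j}$. By (19), for $j\ge i$,
$$\|S_{i-j-1}v_{j+1}-S_{i-j}v_j\|_X\le Ce^{j-i-\delta j}.$$
Summing over $j$, we find that $S_{-j}v_j$ converges to some $v_\infty\in\mathcal C$, and that $\|S_i(w-v_\infty)\|_X\le Ce^{-\delta i}$.

Since $\delta>1$, interpolation with the bounds on higher derivatives gives $|w-v_\infty|\le Ce^{-t}$. With (17), this is the assertion. The limit is unique because two periodic functions whose difference tends to $0$ are equal. ∎

## 7. Proof of Theorem 2(b)

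Let $q_*<q<p$, so that $0<\mu<\alpha$. We use Li's Liouville theorem [L]: for these $q$, the equation $u=I(u^q)$ has no positive locally bounded solution on $\mathbb R^n$.

**Lemma 12.** Every nonzero $v\in\mathcal M$ tends to $v_c$ at $+\infty$. If also $\inf v>0$, then $v\equiv v_c$.

*Proof.* With $a_1,a_2$ from Lemma 6(b), put
$$Zw=w'+(a_2-a_1)(w-e*w),\qquad e(t)=a_1e^{-a_1t}1_{t>0}.$$
The symbol of $Z$ is $Z(\xi)=i\xi(a_2+i\xi)/(a_1+i\xi)$. By Lemma 6(b),
$$\Omega(\xi):=-\operatorname{Re}\big[Z(\xi)/P(\mu+i\xi)\big]>0\qquad(\xi\ne0).$$

Let $f=v^q-v_c^q$, and let $G(s)=\int_{v_c}^s(r^q-v_c^q)\,dr$. Since $G$ is convex and $e$ is a probability density,
$$f\cdot Z(K_\mu*f)=G'(v)\,Zv\ge Z\big(G(v)\big).\tag{20}$$

Let $\chi_L$ be a cutoff equal to $1$ on $[-L,L]$, supported in $[-L-1,L+1]$, and with $|\chi_L'|\le2$. Put $d_L(t)=\big||t|-L\big|$. The kernels $K_\mu$ and $e$ have exponential moments, and $f,f'$ are bounded. Hence
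$$|Z^*(\chi_L^2)|+\big|\chi_LZ(K_\mu*f)-Z\big(K_\mu*(\chi_Lf)\big)\big|\le Ce^{-cd_L}.$$
Multiply (20) by $\chi_L^2$ and integrate. Since $|G(v)|\le C|f|$, Plancherel's theorem gives
$$\int\Omega\,|\widehat{\chi_Lf}|^2\,d\xi\le C\int|f|e^{-cd_L}\,dt\le C.\tag{21}$$

Let $\hat\zeta\in C_c^\infty(\mathbb R\setminus\{0\})$. By (21) and Fatou's lemma, $\zeta*f\in L^2$. Being Lipschitz, $\zeta*f$ tends to $0$ at $\pm\infty$. So every limit of translates of $f$ at $\pm\infty$ has Fourier support in $\{0\}$, and is therefore constant. Thus $v$ has a limit in $\{0,v_c\}$ at each end.

The limit at $+\infty$ cannot be $0$, by Lemma 5 and the Liouville theorem. If $\inf v>0$, both limits are $v_c$, and the middle term of (21) tends to $0$. Then $\zeta*f=0$ for every $\zeta$, so $f\equiv0$. ∎

Now let $u$ be a singular solution of (2).

*Upper bound.* Suppose $|x_k|^\gamma u(x_k)\to\infty$ with $x_k\to0$. Rescale at a maximum point of $(|x_k|/2-|x-x_k|)^\gamma u(x)$. This gives solutions $u_k$ with $u_k(0)=1$ and $u_k\le2^\gamma$ on balls exhausting $\mathbb R^n$.

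The part of the potential coming from $|y|>L$ is bounded at $0$, and it varies by a factor $1+O(|x|/L)$. So a subsequence converges locally uniformly to a solution of $\tilde u=I(\tilde u^q)+a$, with $a\ge0$ constant and $\tilde u(0)=1$. Finiteness of the potential forces $a=0$. This contradicts the Liouville theorem.

*Convergence.* Thus $U=|x|^\gamma u$ is bounded for large $t$, and its translates are locally precompact. By dominated convergence, the Liouville theorem and Lemma 4, their limits lie in $\mathcal M$. Let $w$ be the spherical mean of $U$. By Lemma 5, $\limsup w>0$.

Suppose $\liminf w=0$, and fix $0<\epsilon<\min(v_c,\limsup w)$. Choose $t_k<s_k$ tending to $\infty$ with
$$w(t_k)=\epsilon,\qquad w\le\epsilon\text{ on }[t_k,s_k],\qquad w(s_k)\to0.$$
Nonzero elements of $\mathcal M$ are positive, so $s_k-t_k\to\infty$. A limit of $S_{t_k}w$ is then nonzero and at most $\epsilon$ on $[0,\infty)$. This contradicts Lemma 12.

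Hence $\liminf w>0$. By Lemma 12, every limit of translates of $U$ equals $v_c$. ∎

## 8. Proof of Theorem 3

By a subsequence argument, it suffices to consider parameters as in the theorem with $n\to\infty$ and $q\to\bar q>1$, and to find $c\sqrt n$ solutions for large $n$. We have
$$\alpha+\mu=\frac{2\sigma}{q-1},\qquad\alpha-\mu=\frac{2\alpha(q-q_*)}{q-1},\qquad\mu=\frac{\alpha(p-q)}{q-1}.$$
So $\sigma$, $\alpha\pm\mu$ and $|\mu|$ are all comparable to $n$. With $v=v_cw$, equation (6) becomes
$$w=k*w^q,\tag{22}$$
where $k=P(\mu)K_\mu$ is a probability density.

*Step 1: a central limit theorem.* Let $\ell=-\log P$, so that $\hat k(\xi)=e^{\ell(\mu+i\xi)-\ell(\mu)}$. The density $k$ has mean $M=-\ell'(\mu)$ and variance $\varsigma^2=\ell''(\mu)$. The standard asymptotics of $\Gamma'/\Gamma$ and its derivatives give
$$M=\frac12\log\frac{1+2\sigma/(\alpha+\mu)}{1+2\sigma/(\alpha-\mu)}+O(n^{-1}),$$
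$$\varsigma^2=\frac12\sum_\pm\Big(\frac1{\alpha\pm\mu}-\frac1{\beta\pm\mu}\Big)+O(n^{-2}),$$
and $|\ell'''(\mu+i\xi)|\le Cn^{-2}$ for all real $\xi$. Therefore
$$\varsigma\asymp n^{-1/2},\qquad|M|/\varsigma\asymp\sqrt n,\tag{23}$$
and
$$m_n(\xi):=e^{iM\xi/\varsigma}\,\hat k(\xi/\varsigma)=\exp\big(-\tfrac12\xi^2+O(|\xi|^3n^{-1/2})\big).$$

The quantity (4) increases with $x$. Together with $\Gamma(z+1)=z\Gamma(z)$, this gives
$$|\hat k(\xi)|\le\prod_{0\le j<\lfloor\sigma\rfloor}\Big(1+\frac{\xi^2}{(\alpha+\mu+2j)^2}\Big)^{-1/2}\le\Big(1+\frac{\xi^2}{n^2}\Big)^{-\lfloor\sigma\rfloor/2}.$$
So $|m_n(\xi)|\le C(1+\xi^2)^{-2}$ for large $n$. Consequently
$$\sup_\xi\,(1+\xi^2)\,\big|m_n(\xi)-e^{-\xi^2/2}\big|\to0.\tag{24}$$

On $H^1(\mathbb R/2\pi\mathbb Z)$, let $A_{n,\omega}$ and $G_\omega$ multiply $e^{ijx}$ by $m_n(j\omega)$ and $e^{-j^2\omega^2/2}$ respectively. The function $w(t)=W(\omega t/\varsigma)$ solves (22) provided that
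$$W=S_{-\theta}A_{n,\omega}W^q\qquad\text{and}\qquad\omega M/\varsigma-\theta\in2\pi\mathbb Z.\tag{25}$$

*Step 2: the limit equation.* Consider $W=G_\omega W^{\bar q}$ among even functions, and put $\lambda=e^{\omega^2/2}$. A branch bifurcates from $W=1$ at $\lambda=\bar q$, where the kernel is spanned by $\cos x$. Comparing Fourier coefficients gives
$$W=1+s\cos x+s^2\Big(-\frac{\bar q}4+\frac{\cos2x}{4(\bar q^2+\bar q+1)}\Big)+O(s^3),$$
$$\lambda=\bar q-\frac{\bar q(\bar q-1)}8\Big(\bar q+2-\frac1{\bar q^2+\bar q+1}\Big)s^2+O(s^3).$$
The coefficient of $s^2$ in $\lambda$ is nonzero, so this is a nondegenerate pitchfork. For small $s>0$, the linearization
$$\psi\mapsto\psi-G_\omega(\bar qW^{\bar q-1}\psi)$$
is therefore invertible on even functions.

On odd functions its kernel contains $W'$. By perturbation from $s=0$, that kernel has dimension at most one. The linearization is self-adjoint in $L^2(W^{\bar q-1}dx)$, so $W'$ is not in its range.

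We thus obtain a compact interval $J$ of positive length and positive solutions $W_\omega$, $\omega\in J$, with nonzero first harmonic. At $(W_\omega,0)$, the map
$$(W,\theta)\mapsto\Big(W-S_{-\theta}G_\omega W^{\bar q},\ \int_0^{2\pi}W\sin x\,dx\Big)$$
has invertible derivative.

*Step 3: matching the shift.* Replace $G_\omega$ and $\bar q$ in this map by $A_{n,\omega}$ and $q$. By (24), the change tends to $0$ in $C^1$ with respect to $(W,\theta)$, uniformly for $\omega\in J$. For large $n$, the contraction principle gives solutions $(W_{n,\omega},\theta_n(\omega))$ of the first equation in (25). They are continuous in $\omega$ and converge uniformly to $(W_\omega,0)$.

By (23), the image of $J$ under the continuous function
$$\omega\mapsto\omega M/\varsigma-\theta_n(\omega)$$
is an interval of length at least $c\sqrt n$. After decreasing $c$, the second condition in (25) therefore holds for at least $c\sqrt n$ distinct values of $\omega$.

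Each such $\omega$ gives a positive periodic solution of (22), which is smooth by bootstrapping. Its first harmonic is nonzero, so its least period is $2\pi\varsigma/\omega$. These periods are pairwise distinct. ∎
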